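\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\ep}{$\diamond$\medskip}

\title{Geodesic conjugacy rigidity for nonpositively curved three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed three-manifold of nonpositive sectional curvature. We show that any closed Riemannian manifold whose geodesic flow is $C^1$ conjugate to that of $N$ is isometric to $N$. When $N$ has rank one, the conjugacy is the derivative of an isometry, up to a constant time shift. No hyperbolicity of the flow is assumed, and nothing is assumed about the curvature of the second manifold. The proof rests on a sharp inequality: a Legendrian sphere over a Hadamard three-manifold, with two focal points on each of its geodesics, has focal area at most $4\pi$.
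\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M, N$ be closed connected smooth Riemannian manifolds, and write $g_t$ for either geodesic flow. A {\it geodesic conjugacy} is a homeomorphism $\phi : T^1M \to T^1N$ with $\phi \circ g_t = g_t \circ \phi$ for all $t$. We call it $C^1$ if it is a $C^1$ diffeomorphism. The derivative of an isometry, followed by some $g_{t_0}$, is a conjugacy, and the conjugacy problem asks whether manifolds with conjugate flows must be isometric. This fails for general metrics \cite{CK}, but Croke \cite{croke1} proved that a closed surface of nonpositive curvature is determined, among all Riemannian surfaces, by the $C^1$ conjugacy class of its flow. We prove the same in dimension three.

Recall that a nonpositively curved manifold has {\it rank one} if some geodesic carries no nonzero parallel normal Jacobi field.

\begin{theorem} \label{mainthm} Let $N$ be a closed three-manifold with sectional curvatures $K \leq 0$, let $M$ be any closed Riemannian manifold, and let $\phi : T^1M \to T^1N$ be a $C^1$ geodesic conjugacy. Then $M$ is isometric to $N$. If $N$ has rank one, then $\phi = g_{t_0} \circ dF$ for some isometry $F : M \to N$ and some $t_0 \in \R$.
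\end{theorem}

The new part is the rank one case. Here $N$ may contain flat tori and flat open sets, and the flow need not be Anosov.

The proof studies the images under $\phi$ of the unit tangent spheres of $M$. These are Legendrian spheres, and along each of their geodesics they focus twice, counting multiplicity. Normalizing the Jacobi fields at the two focal points gives such a sphere a Riemannian metric, which we call its {\it focal metric} (Definition \ref{focaldef}). For a unit tangent sphere of $N$ this is the round metric.

\begin{theorem} \label{areathm} Let $Y$ be a complete, simply connected three-manifold with $K \leq 0$, and let $\Lambda : S^2 \to T^1Y$ be a $C^1$ Legendrian embedding with exactly two focal times, counted with multiplicity, along each of its geodesics. Then the area of the focal metric of $\Lambda$ is at most $4\pi$.
\end{theorem}

An average along the flow gives the opposite inequality for the spheres coming from a conjugacy, and the equality case gives the isometry.

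One source of the conjugacy problem is the problem of extending Moebius maps to isometries. A Moebius homeomorphism $f$ between boundaries of proper, geodesically complete CAT(-1) spaces induces a conjugacy $\phi_f$ of the geodesic flows. Biswas \cite{biswas} used $\phi_f$ to construct the circumcenter extension $\hat f$, and showed that $\hat f$ is a $(1, \log 2)$-quasi-isometry which is an isometry as soon as $f$ has any isometric extension. Thus for equivariant $f$ between universal covers of closed three-manifolds, Theorem \ref{mainthm} shows that $\hat f$ is an isometry whenever $\phi_f$ is $C^1$. In negative curvature the problem for continuous conjugacies is equivalent to the marked length spectrum conjecture of Burns and Katok \cite{BK}, proved for surfaces by Otal \cite{otal} and Croke \cite{croke1}.

In dimension at least three, $C^1$ conjugacy rigidity was proved for negatively curved locally symmetric spaces by Besson, Courtois and Gallot \cite{BCG}, and for manifolds with a parallel vector field by Croke and Kleiner \cite{CK}. Between two nonpositively curved manifolds, a continuous conjugacy is known to force isometry in higher rank \cite{CEK} and for graph manifolds \cite{croke2}. Guillarmou and Lefeuvre \cite{GL} proved local marked length spectrum rigidity near nonpositively curved metrics with Anosov flow. See \cite{BM} for a discussion of the open problems.

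Our overall scheme, which plays a Gauss-Bonnet inequality on the image of each fibre against an average along the flow, is that of Croke \cite{croke1} for surfaces. In dimension three the Gauss-Bonnet formula contains the curvature of the plane orthogonal to the geodesic. This curvature does not enter the Jacobi equation, and it is multiplied by a Jacobian of varying sign. We get around this by moving each point of the sphere along its geodesic, to the time at which a saddle of a distance function stops joining two components of a sublevel set. The resulting surface folds onto itself in $Y$, and the curvature terms of its sheets add up to a quantity with a sign. The division of saddles into two types is the one used in persistent homology \cite{ELZ}.

Finally we note two limits of the result. It does not treat conjugacies which are only continuous, so it does not settle the marked length spectrum problem in nonpositive curvature. We also do not know whether Theorem \ref{areathm} holds in higher dimensions.

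\section{Jacobi fields and focal times}

We first fix notation, for an arbitrary complete three-manifold $Y$. Let $\pi : T^1Y \to Y$ be the projection, $\mathcal G$ the generator of the geodesic flow, and $\alpha(\xi) = \langle v, d\pi\, \xi \rangle$ the contact form, where $\xi \in T_vT^1Y$. The map $\xi \mapsto J(t) = d\pi\, dg_t\, \xi$ identifies $\ker \alpha_v$ with the space of normal Jacobi fields along the geodesic $\gamma_v$. It identifies $-d\alpha$ with the symplectic form
$$
\omega(J, \tilde J) = \langle J, \tilde J' \rangle - \langle J', \tilde J \rangle .
$$
Let $V_t$ be the Lagrangian plane of fields vanishing at time $t$. Then $V_0$ is the tangent plane of the fibre.

The {\it velocity} of a $C^1$ curve $L_s$ of Lagrangian planes is the quadratic form $q_s(J_s) = \omega(J_s, \partial_s J_s)$ on $L_s$, where $J_s \in L_s$ is any $C^1$ curve. Differentiating $J_t(t) = 0$ shows that
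\begin{equation} \label{velocity}
\hbox{the velocity of } V_t \hbox{ is the form } J \mapsto |J'(t)|^2 .
\end{equation}
Given transverse Lagrangian planes $E, E'$, any Lagrangian plane $L$ transverse to $E$ is the graph of a linear map $E' \to E$. We write it as $\{f + Gf\}$, and identify $G$ with the quadratic form $\omega(f, Gf)$ on $E'$. We call $G$ the {\it coordinate} of $L$. The velocity of a curve is then the derivative of its coordinate, and the intersection of two planes corresponds to the kernel of the difference of their coordinates.

\begin{lemma} \label{growth} Suppose $E$ is transverse to every $V_t$, and all fields in $E$ are bounded for $t \geq 0$. Then the coordinate $G(t)$ of $V_t$ is strictly increasing, and its eigenvalues tend to $+\infty$ as $t \to +\infty$.
\end{lemma}

\pf Let $J_t = f + G(t)f$. By (\ref{velocity}), $\dot G(t)(f) = |J_t'(t)|^2$. For $e \in E$ we have $\omega(f, e) = \omega(J_t, e) = -\langle J_t'(t), e(t) \rangle$. Hence $|J_t'(t)| \geq c|f|$ for all $t \geq 0$, with $c > 0$ independent of $f$ and $t$. \ep

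A {\it focal time} of a Lagrangian plane $L$ is a time $t$ with $L \cap V_t \neq 0$, and its multiplicity is $\dim (L \cap V_t)$. In coordinates near $t$, exactly that many eigenvalues of the difference of the coordinates of $V_t$ and $L$ cross zero, all upwards. It follows that focal times depend continuously on $L$, on the geodesic and on the metric (in the $C^2$ topology), and that their number in a compact interval with nonfocal endpoints is locally constant.

For the rest of this section $Y$ is oriented and has $K \leq 0$. For a Jacobi field $J$ the function $|J|$ is then convex, and
\begin{equation} \label{convex}
\langle J', J \rangle' \geq |J'|^2 .
\end{equation}
The fields with $|J|$ nonincreasing form a Lagrangian plane $E^+$, and those with $|J|$ nondecreasing form a Lagrangian plane $E^-$. These planes are flow-invariant, depend continuously on $v$, and are transverse to every $V_t$. We have $V_t \to E^{\pm}$ as $t \to \pm\infty$. The intersection $E^+ \cap E^-$ is the space of bounded fields, and these are parallel. For these facts see \cite{ballmann2}.

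\begin{definition} \label{focaldef} A Lagrangian plane $L$ is {\it focusing} if it has two focal times $t_1 \leq t_2$, counted with multiplicity. If $t_1 < t_2$, choose $J_1, J_2 \in L$ with
$$
J_i(t_i) = 0, \qquad |J_i'(t_i)| = 1 .
$$
They are independent, as there are no conjugate points. The {\it focal metric} is the inner product on $L$ for which $J_1, J_2$ are orthonormal. If $t_1 = t_2$, the focal metric is $J \mapsto |J'(t_1)|^2$, and $J_1, J_2$ denotes any orthonormal basis.
\end{definition}

Once $L$ has two focal times it has no others. Indeed $\langle J', J \rangle(t_2) \geq 0$ for all $J \in L$, as one sees by writing $J$ in the basis $J_1, J_2$ and using $\omega(J_1, J_2) = 0$. By (\ref{convex}), no nonzero $J \in L$ then vanishes after $t_2$. Times before $t_1$ are excluded in the same way, and taking $t_1, t_2$ to be consecutive focal times gives the claim. So being focusing is an open condition.

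\begin{lemma} \label{focalcont} The focal metric depends continuously on the focusing plane, the geodesic and the Riemannian metric. If $L_s$ is a $C^1$ curve of focusing planes with velocity $q_s$, then $t_1 + t_2$ is a differentiable function of $s$, and
$$
\frac{d}{ds}(t_1 + t_2) = q_s(J_1) + q_s(J_2).
$$
Where $t_1 < t_2$ we have $dt_i/ds = q_s(J_i)$ for $i = 1, 2$.
\end{lemma}

\pf Continuity needs checking only when distinct focal times tend to a common limit. In a parallel frame,
$$
0 = \omega(J_1, J_2) = -\langle J_1'(t_1), J_2(t_1) \rangle = (t_2 - t_1)\left( \langle J_1'(t_1), J_2'(t_2) \rangle + o(1) \right).
$$
So every limit of $(J_1, J_2)$ is orthonormal for the limiting focal metric.

Now let $t_*$ be a focal time of $L_0$. The difference of the coordinates of $V_t$ and $L_s$, restricted to its kernel $L_0 \cap V_{t_*}$ at $(t, s) = (t_*, 0)$, is
$$
(t - t_*)|J'(t_*)|^2 - s\, q_0(J) + o(|t - t_*| + |s|).
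$$
Hence the focal times of $L_s$ near $t_*$ are $t_* + s\lambda + o(s)$, where $\lambda$ runs through the eigenvalues of $q_0$ on $L_0 \cap V_{t_*}$ with respect to $|J'(t_*)|^2$. Both formulas follow. \ep

For a focusing plane put
$$
b(t) = \det(\gamma', J_1, J_2)(t), \qquad d(t) = \det(\gamma', J_1', J_2')(t).
$$
If $t_1 < t_2$, then $J_1'(t_1)$ and $J_2(t_1)$ are nonzero and orthogonal, so $b$ has a simple zero at $t_1$, and likewise at $t_2$. If $t_1 = t_2$, then $b$ has a double zero there. We orient $L$, and choose the basis $J_1, J_2$, so that $b > 0$ outside $[t_1, t_2]$. Then $b < 0$ on $(t_1, t_2)$.

\begin{lemma} \label{between} For $t_1 \leq t \leq t_2$ we have $d(t) \geq 1$.
\end{lemma}

\pf If $t_1 = t_2$ then $d(t_1) = 1$. Otherwise it is enough to consider $t_1 < t < t_2$. Convexity of $|J_i|$ and the normalization give $\langle J_1', J_1 \rangle \geq |J_1|$ and $\langle J_2', J_2 \rangle \leq -|J_2|$. Since $\langle J_1', J_2 \rangle = \langle J_2', J_1 \rangle$, we get
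$$
d \cdot b = \langle J_1', J_1 \rangle \langle J_2', J_2 \rangle - \langle J_1', J_2 \rangle^2 \leq -|J_1||J_2| \leq -|b| = b .
$$
Dividing by $b < 0$ gives the result. \ep

\section{The Gauss-Bonnet form and saddles of distance functions}

In this section and the next, $Y$ and $\Lambda$ are as in Theorem \ref{areathm}, and $Y$ is oriented. The tangent planes of $\Lambda$ are focusing, so $S^2$ acquires an orientation, continuous functions $t_1 \leq t_2$, and a continuous focal metric. Let $dA$ be the area form of this metric. Write $\gamma_p$ for the geodesic with initial vector $\Lambda(p)$, and define maps on $S^2 \times \R$ by
$$
\Psi(p, t) = \gamma_p'(t) \in T^1Y, \qquad \psi(p, t) = \gamma_p(t) \in Y .
$$
We orient $S^2 \times \R$ by $dt \wedge dA$. The Jacobian of $\psi$ is then $b(t)$, so
\begin{equation} \label{reverse}
\psi \hbox{ is an orientation-reversing local diffeomorphism on } \{t_1 < t < t_2\}.
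\end{equation}

Choose $C > \max |t_i|$, let $D = \psi(S^2 \times [-C, C])$, and choose $T > C + \operatorname{diam} D + 2$. The map $\sigma = \psi(\cdot, -T)$ is an immersion of $S^2$ in $Y$, with unit normal $\Psi(\cdot, -T)$.

\begin{lemma} \label{analytic} It suffices to prove Theorem \ref{areathm} when $\Lambda$ is real analytic and the metric is real analytic on a ball containing $\psi(S^2 \times [-T, T])$.
\end{lemma}

\pf Identify $Y$ with $\R^3$ by the exponential map at a point $o$. Let $g$ be the metric and $h = \epsilon\, d(o, \cdot)^2$. For orthonormal $e, e'$, the curvature of $e^{2h}g$ on their span is at most
$$
e^{-2h}\left( K(e, e') - \nabla^2 h(e,e) - \nabla^2 h(e', e') \right) < 0 .
$$
Approximating this complete metric by polynomials on a large ball, and cutting off, gives a complete negatively curved metric which is analytic on that ball. It is as close to $g$ there as we wish, in the $C^3$ topology.

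Since $\sigma$ is a $C^1$ immersion with $C^1$ unit normal, its local images are graphs of $C^2$ functions. So after a $C^1$ reparametrization of $S^2$ it is of class $C^2$. Approximate it in $C^2$ by an analytic immersion, and flow the unit normal for time $T$, using the new metric. The result is an analytic Legendrian map which is $C^1$ close to $\Lambda$. It is therefore an embedding with focusing tangent planes, and its focal area is close to that of $\Lambda$ by Lemma \ref{focalcont}. The strict inequalities defining $C$ and $T$ persist. \ep

We assume analyticity from now on. Define the symmetric endomorphism
$$
P = \operatorname{Ric} - \tfrac{1}{2}\operatorname{Scal} \cdot \operatorname{Id}
$$
of $TY$. For a unit vector $v$ we have $\langle Pv, v \rangle = -K(v^{\perp})$, so $P \geq 0$. For $\xi \in T_vT^1Y$ let $\xi_h = d\pi\, \xi$, and let $\xi_v \in v^{\perp}$ be the vertical component. Define two 2-forms on $T^1Y$ by
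$$
\delta(\xi, \eta) = \det(v, \xi_v, \eta_v), \qquad \kappa(\xi, \eta) = \det(Pv, \xi_h, \eta_h).
$$
The following is the form used in Chern's proof of the Gauss-Bonnet formula \cite{chern}.

\begin{lemma} \label{gb} The form $\delta - \kappa$ is closed, and
$$
\int_{S^2 \times \{-T\}} \Psi^*(\delta - \kappa) = 4\pi .
$$
\end{lemma}

\pf Let $(v, e_1, e_2)$ be a local positive orthonormal frame of $\pi^*TY$, and let $\theta = \langle \nabla e_2, e_1 \rangle$. Then
$$
d\theta(\xi, \eta) = \langle R(\xi_h, \eta_h)e_2, e_1 \rangle + \delta(\xi, \eta).
$$
In dimension three the curvature term equals $-\langle P(\xi_h \times \eta_h), e_1 \times e_2 \rangle$, which is $-\kappa(\xi, \eta)$. Thus $\delta - \kappa = d\theta$ locally. By the Gauss equation, the pull-back of this form to $S^2 \times \{-T\}$ is the curvature form of the immersed sphere $\sigma$. The orientations agree because $b(-T) > 0$. \ep

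Let $O$ be a subanalytic open neighbourhood of $D$, contained in the $1$-neighbourhood of $D$ and in the ball on which the metric is analytic. If $\gamma_p(t) \in O$ then $|t| < T$. For $y \in O$ define an analytic function on $S^2$ by
$$
u_y(p) = d(y, \sigma(p)).
$$
Its critical points are the points $p$ for which $y = \gamma_p(t)$ for some $t$, and the critical value is $t + T$. So we may identify them with the points of $\psi^{-1}(y)$. By the Morse index theorem for focal points, $p$ is a nondegenerate minimum if $t < t_1(p)$, a nondegenerate saddle if $t_1(p) < t < t_2(p)$, and a nondegenerate maximum if $t > t_2(p)$. We call $\gamma_p'(t) \in T_yY$ the {\it direction} of the critical point. If a critical point varies differentiably with $y$, then by the first variation formula the differential of its critical value is the inner product with its direction. Since $\Lambda$ is injective,
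\begin{equation} \label{distinct}
\hbox{distinct critical points with the same value have distinct directions.}
\end{equation}

Near a nondegenerate saddle $p$ of a function $u$, the set $\{u < u(p)\}$ consists of two sectors. We call the saddle {\it merging} if these lie in different components of $\{u < u(p)\} \subset S^2$.

\begin{lemma} \label{monotone} Let $t_1(p) < t < t' < t_2(p)$. If the saddle $(p, t')$ is merging, then so is $(p, t)$.
\end{lemma}

\pf Let $u, u'$ be the functions belonging to $\gamma_p(t), \gamma_p(t')$. The triangle inequality gives $u' - u'(p) \leq u - u(p)$. Hence $\{u < u(p)\} \subset \{u' < u'(p)\}$, and a vector $e$ on which the Hessian of $u$ is negative has the same property for $u'$. A short curve through $p$ tangent to $e$ therefore has its two halves in opposite sectors, for both functions. If these halves can be joined in the smaller sublevel set, they can be joined in the larger one. \ep

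Let $\tau(p) \in [t_1(p), t_2(p)]$ be the supremum of the times $t$ at which $(p, t)$ is a merging saddle, with $\tau(p) = t_1(p)$ if there are none. Put
$$
U = \{ (p, t) : -T < t < \tau(p) \}.
$$
By Lemma \ref{monotone}, apart from the graphs of $t_1$ and $\tau$, the part of $U$ above $t = -C$ consists exactly of the minima and the merging saddles.

\section{Focal area of Legendrian spheres}

We will apply Stokes' theorem to $U$. We use the standard stratification and triangulation properties of subanalytic sets and maps, together with Stokes' theorem for subanalytic chains \cite{BiM, hardt}.

Let $\Sigma \subset O$ be the set of $y$ for which $u_y$ has a degenerate critical point, or two critical points with the same value. It is closed in $O$ and subanalytic. The degenerate critical points form the graphs of $t_1$ and $t_2$, which have dimension two. By (\ref{distinct}), two nondegenerate critical values cannot agree on an open set. So $\dim \Sigma \leq 2$.

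For $y \notin \Sigma$, the function $u_y$ is a Morse function with distinct critical values, so whether a saddle is merging does not change when $y$ moves slightly. Thus, up to a null set, $U$ is a finite union of cells of a subanalytic triangulation of $S^2 \times [-T, T]$. As an integral chain it has boundary
$$
\partial U = W - S^2 \times \{-T\},
$$
where the subanalytic 2-cycle $W$ is supported in $\psi^{-1}(\Sigma) \cap \{t_1 \leq t \leq t_2\}$. We do not need $\tau$ to be continuous.

\begin{lemma} \label{generic} There is a subanalytic set $\Sigma' \subset \Sigma$ of dimension at most one such that the following hold at each $y \in \Sigma \setminus \Sigma'$.

\smallskip

\noindent (1) $\Sigma$ is an analytic surface near $y$.

\smallskip

\noindent (2) $u_y$ has finitely many critical points. Each is either nondegenerate, or a fold point of $\psi$ whose fold surface coincides with $\Sigma$ near $y$.

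\smallskip

\noindent (3) Two critical values which agree at $y$ agree along $\Sigma$ near $y$.

\smallskip

\noindent (4) No other critical point has the same value as a fold point.
\end{lemma}

\pf We discard from $\Sigma$ its singular and lower dimensional strata. On the set $\{t = t_1 = t_2\}$ the map $\psi$ has rank one, so the image of this set has dimension at most one, and we discard it too. The rest of the critical set of $\psi$ is an analytic surface along which the Jacobian $b$ vanishes to first order. The points where $\psi$ fails to immerse this surface have image of dimension at most one, which we also discard. The remaining critical points of $\psi$ are Whitney folds. For the remaining $y$ the compact set $\psi^{-1}(y)$ is discrete, hence finite. This gives (1) and (2).

Each critical value now continues to an analytic function on $\Sigma$ near $y$. Two such functions either agree identically or agree on a set of dimension at most one, and discarding these sets gives (3).

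At a fold, the image of $d\psi$ is $T_y\Sigma$, and it contains the direction $v_0$ of the critical point. If another critical point, with direction $v_1$, had the same value, then by (3) the orthogonal projection of $v_1$ to $T_y\Sigma$ would be $v_0$. Both are unit vectors, so $v_1 = v_0$. This contradicts (\ref{distinct}). \ep

The sign in Theorem \ref{areathm} comes from the next proposition.

\begin{prop} \label{flux} We have $\displaystyle \int_W \Psi^*\kappa \leq 0$.
\end{prop}

\pf The form $\kappa$ involves only horizontal components. So the part of $W$ lying over $\Sigma'$, on which $\psi$ has rank at most one almost everywhere, contributes nothing. We compute the rest as an integral over $\Sigma \setminus \Sigma'$. Fix $y$ in this set, and a unit normal $\nu$ to $\Sigma$ at $y$.

\medskip

{\it Step 1: only saddles contribute.} Nondegenerate minima and maxima are not in the support of $W$. Consider a fold point over $y$, with critical value $c$. By Lemma \ref{generic}(4) there is $\epsilon > 0$ such that, for $y'$ near $y$, the only critical points of $u_{y'}$ with values in $[c - \epsilon, c + \epsilon]$ are those near the fold, and $c \pm \epsilon$ are regular values. The numbers $n_{\pm}$ of components of $\{u_{y'} \leq c \pm \epsilon\}$ do not depend on $y'$. On one side of $\Sigma$ there are no critical points in this range of values, so $n_+ = n_-$.

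On the other side there are two. They are a minimum and a saddle if the fold lies on the graph of $t_1$, and a saddle and a maximum if it lies on the graph of $t_2$. Now $n_+ - n_-$ is the number of minima minus the number of merging saddles in the range. So in the first case the saddle is merging, and $U$ contains almost all of a neighbourhood of the fold point. In the second case it is not merging, and $U$ misses almost all of such a neighbourhood. In neither case is the fold point in the support of $W$.

\medskip

{\it Step 2: the contribution of the saddles.} Let $v_1, \dots, v_k$ be the directions of the nondegenerate saddles of $u_y$. Each saddle continues to nearby points $y'$. Let $I_{\pm}$ be the set of indices of those which are merging on the side of $\Sigma$ into which $\pm\nu$ points.

Suppose $j \in I_- \setminus I_+$. Near this saddle, $\psi$ maps $U$ onto the negative side of $\Sigma$, whose outward normal is $\nu$. By (\ref{reverse}), the corresponding sheet of $W$ contributes $-\langle Pv_j, \nu \rangle$ per unit area of $\Sigma$. In the same way an index in $I_+ \setminus I_-$ contributes $+\langle Pv_j, \nu \rangle$, and the other indices contribute nothing. The density to be integrated over $\Sigma$ is therefore
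\begin{equation} \label{density}
\langle Pz, \nu \rangle, \qquad z = \sum_{j \in I_+} v_j - \sum_{j \in I_-} v_j .
\end{equation}

\medskip

{\it Step 3: $z$ is a nonpositive multiple of $\nu$.} It is enough to show this for the part of the sum coming from the saddles at a single critical value $c$. No fold has this value. By Lemma \ref{generic}(3) the directions $v_j$ of these saddles all have the same projection to $T_y\Sigma$. By (\ref{distinct}), the numbers $w_j = \langle v_j, \nu \rangle$ are then distinct.

Choose $\epsilon$ so that $c$ is the only critical value of $u_y$ in $[c - \epsilon, c + \epsilon]$. Form a graph whose vertices are the components of $\{u_y \leq c - \epsilon\}$, with one edge for each saddle at level $c$. The edge joins the components reached by the two descending gradient lines of the saddle. These lines meet no critical point on their way to level $c - \epsilon$, so the same graph describes $u_{y'}$ for all $y'$ near $y$.

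At $y' = \exp_y(s\nu)$ the value of the $j$th saddle is $c + sw_j + O(s^2)$. As the level rises from $c - \epsilon$ to $c + \epsilon$, the edges are added in the order of these values. Any minima in this range only create separate components, and any maxima do not change the components. So a saddle is merging exactly when the endpoints of its edge are not connected by the earlier edges.

This is Kruskal's greedy algorithm \cite{kruskal}. For $s > 0$ it selects the spanning forest of least total weight $\sum w_j$, and for $s < 0$ the spanning forest of greatest total weight. Both forests have the same number of edges, so the tangential parts of the $v_j$ cancel in $z$. The normal part is the least weight minus the greatest, which is at most zero.

\medskip

Hence $z = -\lambda\nu$ with $\lambda \geq 0$, and the density (\ref{density}) is $-\lambda \langle P\nu, \nu \rangle = \lambda K(T_y\Sigma) \leq 0$. \ep

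\noindent{\bf Proof of Theorem \ref{areathm}:} By Lemma \ref{gb} and Stokes' theorem on $U$,
$$
\int_W \Psi^*\delta - \int_W \Psi^*\kappa = 4\pi .
$$
The vertical component of $\mathcal G$ is zero, so $\Psi^*\delta = d(p, t)\, dA$, where $d(p, \cdot)$ is the function of Lemma \ref{between} for the tangent plane at $p$. The exterior derivative of this form is $\partial_t d(p,t)\, dt \wedge dA$. Stokes' theorem and integration in $t$ give
$$
\int_W \Psi^*\delta = \int_{S^2} d(p, \tau(p))\, dA .
$$
Since $t_1 \leq \tau \leq t_2$, Lemma \ref{between} and Proposition \ref{flux} now give
$$
\int_{S^2} dA \leq \int_{S^2} d(p, \tau(p))\, dA = 4\pi + \int_W \Psi^*\kappa \leq 4\pi .
$$
\ep

\section{Geodesic conjugacies and isometries}

Let $M, N, \phi$ be as in Theorem \ref{mainthm}. Since $T^1M$ has dimension five, $M$ has dimension three. We use the following published results.

\smallskip

\noindent (a) (Ballmann \cite{ballmann1, ballmann2}) The geodesic flow of a closed nonpositively curved manifold of rank one and dimension at least two has a dense orbit. In particular the open invariant set of vectors with $E^+ \cap E^- = 0$ is dense.

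\smallskip

\noindent (b) (Ma\~n\'e \cite{mane}) On the unit tangent bundle of a closed Riemannian manifold, a continuous flow-invariant Lagrangian subbundle of $\ker \alpha$ is everywhere transverse to $V_0$.

\smallskip

\noindent (c) (Rank rigidity, see \cite{ballmann2}) If a closed nonpositively curved manifold does not have rank one, its universal cover is a Riemannian product or an irreducible symmetric space of higher rank.

\smallskip

\noindent (d) (Croke and Kleiner \cite{CK}) If two closed Riemannian manifolds have $C^1$ conjugate geodesic flows and one has a nonzero parallel vector field, they are isometric.

\smallskip

\noindent (e) (Croke, Eberlein and Kleiner \cite{CEK}) If two closed nonpositively curved manifolds of dimension at least three have conjugate geodesic flows and one has rank at least two, they are isometric.

\smallskip

In the next three statements we assume that $N$ has rank one.

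\begin{lemma} \label{contact} We have $\phi^*\alpha_N = \alpha_M$ and $\phi^*d\alpha_N = d\alpha_M$.
\end{lemma}

\pf The continuous 1-form $\eta = (\phi^{-1})^*\alpha_M - \alpha_N$ is flow-invariant and vanishes on $\mathcal G$. So $\eta = \omega(\zeta, \cdot)$ for a continuous invariant section $\zeta$ of $\ker \alpha_N$. By invariance and compactness, each $\zeta(v)$ is a bounded Jacobi field, so it lies in $E^+ \cap E^-$. By (a), $\zeta$ vanishes on a dense set, hence everywhere. The second equality follows because pull-back by a $C^1$ map commutes with the exterior derivative in the sense of distributions. \ep

Thus $d\phi$ identifies the normal Jacobi fields along $\gamma_v$ with those along $\gamma_{\phi(v)}$, and preserves $\omega$. We use this identification below, and write $V^M_s$ and $V^N_t$ for the two curves of Lagrangian planes in the common space. Focal times are always taken with respect to $N$. Let $L(v) = V^M_0$, the tangent plane at $\phi(v)$ of the image of the fibre through $v$.

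\begin{prop} \label{focusing} The plane $L(v)$ is focusing for every $v \in T^1M$.
\end{prop}

\pf By (b), applied to the pull-backs by $\phi$ of the bundles $E^{\pm}$ of $N$, every $V^M_s$ is transverse to both $E^+$ and $E^-$.

We claim that the focal times of the planes $L(v)$ are uniformly bounded. Otherwise there are $v_k \to v$ and unit vectors $J_k \in L(v_k)$, vanishing in $N$ at times tending to $+\infty$ or to $-\infty$. By convexity of $|J_k|$, a limit of the $J_k$ is a nonzero element of $L(v) \cap E^+$ or of $L(v) \cap E^-$, which is impossible. It follows that the number of focal times of $L(v)$ is locally constant, hence constant.

We compute this number at a vector where $E^+ \cap E^- = 0$. Take $E = E^+$ and $E' = E^-$, and let $G_M(s), G_N(t)$ be the coordinates of $V^M_s, V^N_t$. A field in $E^+$ is bounded in $N$ for positive times. So is its second derivative, by the Jacobi equation, and hence so is its first derivative. As $d\phi^{-1}$ is bounded, the corresponding field in $M$ is also bounded for positive times. Thus Lemma \ref{growth} applies to both curves.

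The form $G_M(s)$ is positive definite for large $s$. It is nondegenerate for all $s$, by transversality to $E^-$, so $G_M(0) > 0$. Also $G_N(t) \to 0$ as $t \to -\infty$, since $V^N_t \to E^-$. Both eigenvalues of $G_N(t) - G_M(0)$ therefore increase strictly from negative to positive values, and there are exactly two focal times. \ep

We now have continuous functions $t_1 \leq t_2$ on $T^1M$. The plane $L(v)$ carries two inner products: its focal metric, and the round metric $|\cdot|_M$ of the fibre of $T^1M$.

\begin{prop} \label{equal} These two inner products coincide, and $t_1, t_2$ are constant.
\end{prop}

\pf Let $J_1, J_2$ be the basis of $L(v)$ from Definition \ref{focaldef}. Let $\rho(v) = 1/|J_1 \wedge J_2|_M$ be the density of the focal area with respect to the round area. Each fibre of $T^1M$ is simply connected, so its image under $\phi$ lifts to a $C^1$ Legendrian embedding in the unit tangent bundle of the universal cover of $N$. By Proposition \ref{focusing} and Theorem \ref{areathm}, the mean of $\rho$ over each fibre is at most one. Hence, for the Liouville probability measure $\mu$ of $M$,
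\begin{equation} \label{upper}
\int \rho \, d\mu \leq 1 .
\end{equation}

Along $\gamma_{\phi(v)}$, the focal times of $V^M_s$ are $s + t_i(g_s v)$. By (\ref{velocity}) in $M$, the velocity of this curve at $s = 0$ is $|\cdot|_M^2$. Lemma \ref{focalcont} gives
\begin{equation} \label{flow}
2 + \mathcal G(t_1 + t_2) = |J_1|_M^2 + |J_2|_M^2 .
\end{equation}
The right side is the trace of one inner product with respect to the other, so it is continuous on $T^1M$. Since $\mu$ is invariant, $\mathcal G(t_1 + t_2)$ has integral zero. The arithmetic-geometric mean inequality, Jensen's inequality and (\ref{upper}) now give
$$
2 = \int \left( |J_1|_M^2 + |J_2|_M^2 \right) d\mu \ \geq\ 2\int \frac{d\mu}{\rho} \ \geq\ \frac{2}{\int \rho\, d\mu} \ \geq\ 2 .
$$
So equality holds throughout. By continuity, $\rho = 1$ everywhere, and $J_1, J_2$ are orthonormal for $|\cdot|_M$ at every point.

By (\ref{flow}), $t_1 + t_2$ is constant along orbits. Where $t_1 < t_2$, Lemma \ref{focalcont} gives $\mathcal G t_i = |J_i|_M^2 - 1 = 0$. So along an orbit the continuous function $t_2 - t_1$ is locally constant wherever it is positive, which forces it to be constant. Thus $t_1, t_2$ are continuous and flow-invariant. The flow of $M$ has a dense orbit, by (a) and the conjugacy, so they are constant. \ep

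\noindent{\bf Proof of Theorem \ref{mainthm}:} Suppose first that $N$ has rank one. If the constants $t_1, t_2$ were distinct, then $L(v) \cap V^N_{t_1}$ would define a continuous line field on each fibre of $T^1M$. The two-sphere has no such field, so $t_1 = t_2$.

Let $\phi' = g_{t_1} \circ \phi$. Then $\pi \circ \phi'$ has zero derivative along the fibres, so $\pi \circ \phi' = F \circ \pi$ for a $C^1$ map $F : M \to N$. Differentiating the identity $F(\gamma_v(t)) = \gamma_{\phi'(v)}(t)$ gives $dF(v) = \phi'(v)$. Thus $dF$ preserves unit vectors, and $F$ is a local isometry. It maps each fibre of $T^1M$ onto a fibre of $T^1N$, and $\phi'$ is bijective, so $F$ is bijective. Hence $F$ is an isometry, and $\phi = g_{-t_1} \circ dF$.

Now suppose that $N$ does not have rank one. There is no irreducible symmetric space of higher rank in dimension three, so by (c) the universal cover of $N$ is the product of a surface and a line. Some finite cover $N'$ of $N$ then has a nonzero parallel vector field. Indeed, if $N$ is flat it is finitely covered by a torus. Otherwise the line factor is preserved by all isometries, and a cover of degree at most two will do.

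In dimension three the projection $T^1M \to M$ is an isomorphism on fundamental groups, and likewise for $N$. So $\phi$ lifts to a $C^1$ conjugacy $T^1M' \to T^1N'$ for some finite cover $M'$ of $M$. By (d), $M'$ is isometric to $N'$, so $M$ has nonpositive curvature. By (e), $M$ is isometric to $N$. $\diamond$

\end{document}
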